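\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem*{LinkingLemma}{Linking Lemma}
\newtheorem*{EmbeddingLemma}{Embedding Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\updim}{\operatorname{updim}}
\newcommand{\obdim}{\operatorname{obdim}}
\newcommand{\CWu}{\operatorname{CWu}}
\numberwithin{equation}{section}

\title{The action dimension of right-angled Artin groups\\ is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
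\maketitle

\begin{abstract}
\noindent The action dimension of a group is the least dimension of a contractible manifold on which it acts properly. We show that no algorithm computes the action dimension of a right-angled Artin group from its defining graph. For each fixed $n\ge 9$, it is undecidable whether such a group acts properly on a contractible $n$-manifold, and whether it is a subgroup of the fundamental group of a closed aspherical $n$-manifold. The proof uses Schreve's coarse Wu invariant in the infinite cyclic cover of the complement of a codimension-two flat.

\medskip
\noindent\textbf{AMS classification numbers}. Primary: 20F36, 20F65, 57S30, 57Q35. Secondary: 20F10, 03D35.
\end{abstract}

\section{Introduction}

The \emph{action dimension} $\actdim(G)$ of a discrete group $G$ is the least $n$ for which $G$ acts properly discontinuously on some contractible $n$-manifold. When $G$ has no torsion, it is the least dimension of an aspherical manifold with fundamental group $G$. Bestvina, Kapovich and Kleiner \cite{bkk} introduced it together with two lower bounds,
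$$\obdim(G)\le\updim(G)\le\actdim(G).$$
The \emph{uniformly proper dimension} $\updim(G)$ asks only for a coarse embedding of $G$ in the manifold. The \emph{obstructor dimension} $\obdim(G)$ is the bound that comes from van Kampen's embedding obstruction. The obstructor dimension gives the right answer for lattices in semisimple Lie groups \cite{bf} and for many Artin groups and related complexes of groups \cite{dh,dls}.

The basic test case is the right-angled Artin group $A_L$ of a finite flag complex $L$. Droms \cite{droms} determined which $A_L$ are $3$-manifold groups. Avramidi, Davis, Okun and Schreve \cite{ados} took up the problem of computing $\actdim(A_L)$ in general, and related it to embeddings of the \emph{octahedralization} $OL$ in spheres. For $L$ of dimension $k$, they proved that $\actdim(A_L)=2k+2$ if $H_k(L;\zz/2)\neq0$, and that $\actdim(A_L)\le 2k+1$ if this homology group vanishes and $k\ne2$. This leaves the following problem.

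\begin{Question}
How can $\actdim(A_L)$ be computed from an arbitrary flag complex $L$? Is it always equal to the obstructor dimension?
\end{Question}

We show that the first part has no solution, and that the answer to the second part is no.

\begin{Theorem}\label{t:main}
Fix $n\ge 9$. There is an algorithm which turns a polynomial $P\in\zz[z_1,\dots,z_k]$ into a finite flag complex $L$ such that
$$\actdim(A_L)=\updim(A_L)=\begin{cases} n &\text{if $P$ has a zero in $\zz^k$,}\\ n+1&\text{otherwise.}\end{cases}$$
In the first case, $A_L$ is a subgroup of the fundamental group of a closed aspherical $n$-manifold.
\end{Theorem}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}, no algorithm decides whether an integer polynomial has an integer zero. We conclude:

\begin{Corollary}
For each $n\ge9$, no algorithm decides, given $L$, whether $A_L$ acts properly on a contractible $n$-manifold. The same holds for the condition $\updim(A_L)\le n$, and for the condition that $A_L$ embeds in the fundamental group of a closed aspherical $n$-manifold.
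\end{Corollary}

This is not an instance of the Adian--Rabin theorem. The input is a graph, and the groups have solvable word and isomorphism problems and explicit finite classifying spaces. The method also produces a specific group for which the van Kampen bound is not sharp.

\begin{Theorem}\label{t:ob}
For each $n\ge 9$ there is a right-angled Artin group with obstructor dimension $n$ and uniformly proper dimension $n+1$.
\end{Theorem}

Our starting point is an idea of Schreve \cite{schreve}. When a group coarsely embeds in a manifold of dimension exactly $\obdim(G)$, the embedding has an integral \emph{coarse Wu invariant}. This class reduces mod $2$ to a nonzero van Kampen class, so it takes nonzero values on suitable cycles. Schreve then obtains a contradiction from a linear relation among the translates of such a cycle under a finite group of symmetries. In this way he shows that certain products of virtual $3$-manifold groups need one more dimension than the obstructor dimension predicts.

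We use the same two steps, but take the symmetries from a covering space. The coarse Wu invariant forces a circle in $L$ to link a flat of codimension two, and a $2$-sphere in $L$ to link a flat of codimension three. The complement of the first flat has an infinite cyclic cover, and linking with the second flat is equivariant under its deck group. Relations in the module $\pi_2$ therefore become equations in quotients of $\zz[t^{\pm1}]$. Since the two Wu numbers are nonzero, these equations can express that a polynomial has an integer zero.

Several ingredients have precedents for finite complexes. Forced linking was combined with homotopy obstructions by Segal--Spie\.z \cite{ss} and Freedman--Krushkal--Teichner \cite{fkt}. Embeddability in codimension one is undecidable by Matou\v sek--Tancer--Wagner \cite{mtw}, and Freedman--Krushkal \cite{fk} encoded the word problem in a relative embedding problem of codimension two. \v Cadek et al.\ \cite{ckmvw} encoded Diophantine equations in extension problems, and Filakovsk\'y--Wagner--Zhechev \cite{fwz} proposed to transfer this to embeddings by forcing linking numbers to be $\pm1$. Skopenkov \cite{sk} observed that their construction only forces these numbers to be odd; see also \cite{ks}. The cyclic cover is what lets us work with odd numbers. Linking numbers in such covers are classical in link theory \cite{ky}, and a similar use of divisibility by powers of $t-1$ appears in work of Dong \cite{dong}. Results on embeddings of general complexes do not apply directly here, for two reasons: only octahedralizations are available, and an action on a contractible manifold does not come with an embedding of $OL$ in a sphere.

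Section \ref{s:back} contains background. In Section \ref{s:wu} we show that certain linking numbers with flats are odd, and in Section \ref{s:eq} we make them equivariant. Section \ref{s:emb} constructs actions. Theorems \ref{t:main} and \ref{t:ob} are proved in Section \ref{s:ex}.

\section{Background}\label{s:back}

Unless stated otherwise, manifolds have empty boundary and coefficients are in $\zz$.

\subsection{Right-angled Artin groups}

Let $L$ be a finite flag complex with vertex set $V$. The group $A_L$ has a generator $g_v$ for each $v\in V$, and two generators commute when their vertices are adjacent. For a subcomplex $K\subset L$, put
$$C(K)=\bigcup_{\sigma\in K}\rr^\sigma\subset\rr^V .$$
The $\ell^1$-unit sphere in $C(K)$ is the simplicial complex $OK$. It has two vertices $v^\pm$ for each vertex $v$ of $K$, and there is a simplicial projection $\pi:OK\to K$. We identify $K$ with the set of points of $OK$ with nonnegative coordinates. The subspaces $\rr^\sigma$ are called \emph{flats}.

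The cone $C(L)$ is also the union of the standard flats through a vertex in the universal cover $EA_L$ of the Salvetti complex. This inclusion is bi-Lipschitz. Indeed, the abelianization map $EA_L\to\rr^V$ is Lipschitz, and points $x\in\rr^\sigma$, $y\in\rr^\tau$ are joined through $\rr^{\sigma\cap\tau}$ by a path of length at most $3|x-y|$.

We use three facts to construct actions.

\begin{itemize}
\item[(F1)] A finite simplicial complex which embeds piecewise linearly in a PL manifold is isomorphic to a subcomplex of a triangulation of that manifold (Adiprasito--Pat\'akov\'a \cite{ap}).
\item[(F2)] If a flag complex is a subcomplex of a finite complex $K$, then it is a full subcomplex of a flag subdivision of $K$ \cite[\S1]{ados}.
\item[(F3)] If $OL$ is a full subcomplex of a finite flag complex $K$, then $g_v\mapsto s_{v^+}s_{v^-}$ embeds $A_L$ in the right-angled Coxeter group $W_K$. The group $W_K$ acts properly and cocompactly on its Davis complex, a CAT(0) cube complex in which every vertex has link $K$ \cite[\S1]{ados}.
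\end{itemize}

\begin{lemma}\label{l:act}
If $OL$ embeds piecewise linearly in $S^{n-1}$, then $A_L$ is a subgroup of the fundamental group of a closed aspherical $n$-manifold. In particular, $\actdim(A_L)\le n$.
\end{lemma}

\begin{proof}
By (F1) and (F2), $OL$ is full in a flag triangulation $K$ of $S^{n-1}$. The Davis complex is then a contractible $n$-manifold, and the commutator subgroup of $W_K$ acts on it freely and cocompactly. This subgroup contains the images of the elements $g_v^2$, which generate a copy of $A_L$.
\end{proof}

\subsection{Coarse topology}

A metric space $M$ is \emph{uniformly contractible around} a subset if, for every $r$, there is $r'$ such that each $r$-ball centered in the subset contracts in the concentric $r'$-ball. Following \cite{bkk,schreve}, $\updim(G)$ is the least dimension of a contractible manifold $M$, with a proper metric, that receives a Lipschitz and uniformly proper map from $G$ and is uniformly contractible around its image.

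Suppose that $\updim(A_L)\le n$. After multiplying by a Euclidean space, we may assume $\dim M=n$. Extend the map $A_L\to M$ over $EA_L$ one skeleton at a time, so that the cubes have uniformly bounded images, and restrict it to $C(L)$. This gives a continuous map $f:C(L)\to M$ with two properties.
\begin{itemize}
\item[(a)] On any set of pairs $(x,y)$, the distance $d(f(x),f(y))$ is bounded if and only if $|x-y|$ is bounded.
\item[(b)] $M$ is uniformly contractible around the image of $f$.
\end{itemize}
We fix such an $f$ until the end of Section \ref{s:eq}, and write $f_s(x)=f(sx)$. By (a), $f$ is proper. If $K$ and $K'$ are disjoint subcomplexes of $L$, then $C(K)$ and $C(K')$ are orthogonal, so
\begin{equation}\label{e:far}
d\big(f(x),f(C(K'))\big)\to\infty\quad\text{as } x\to\infty \text{ in } C(K).
\end{equation}

\begin{lemma}\label{l:retract}
Let $K\subset L$ be a subcomplex, and let $N$ be the open $r$-neighborhood of $f(C(K))$. There is a map $g:N\to C(K)$ and a homotopy from the inclusion $N\to M$ to $f\circ g$ whose tracks have uniformly bounded diameter.
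\end{lemma}

\begin{proof}
Cover $N$ by balls of a fixed radius centered at the points $f(z)$, where $z$ runs over the integer points of $C(K)$. Let $\{\phi_z\}$ be a subordinate partition of unity. By (a), the point $\sum\phi_z(x)z\in\rr^V$ is uniformly close to every $z$ with $\phi_z(x)>0$. Let $\varepsilon$ be its $\ell^\infty$-distance from $C(K)$, and move each of its coordinates toward $0$ by $\varepsilon$, stopping at $0$. The result is a point $g(x)\in C(K)$ which depends continuously on $x$, and $d(x,fg(x))$ is bounded.

As $N$ is an $n$-manifold, its identity map is homotopic, with tracks of diameter less than $1$, to a map that factors through an $n$-dimensional simplicial complex whose simplices have images of diameter less than $1$. Over this complex, (b) lets us build the required homotopy by induction on skeleta.
\end{proof}

\subsection{Classes dual to flats}

Orient $M$. For closed $Z\subset M$ there is a natural duality isomorphism $H^i(M,M-Z)\cong H^{BM}_{n-i}(Z)$ with Borel--Moore homology \cite[Ch.~IX]{iversen}. Let $E$ be an oriented flat of dimension $n-c$, with $c\geq 2$; we say that $E$ has \emph{codimension} $c$. Let
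$$\theta_E\in H^c(M,M-f(E))\qquad\text{and}\qquad\lambda_E\in H^{c-1}(M-f(E))$$
be the class dual to $f_*[E]$ and the unique class with $\delta\lambda_E=\theta_E$. They measure intersection and linking with $f(E)$.

The next lemma is a special case of coarse Alexander duality; compare \cite{kk}.

\begin{lemma}\label{l:alex}
Let $E$ have codimension two, and let $U_r=\{x\in M: d(x,f(E))>r\}$. Then $\varinjlim_r H^3(U_r)=0$.
\end{lemma}

\begin{proof}
We have $H^3(U_r)\cong H^4(M,U_r)\cong H^{BM}_{n-4}(M-U_r)$. By Lemma \ref{l:retract}, for large $r'$ the inclusion $M-U_r\to M-U_{r'}$ is properly homotopic to a composition of proper maps through $E$. Since $E\cong\rr^{n-2}$, the group $H^{BM}_{n-4}(E)$ is zero.
\end{proof}

\subsection{The van Kampen and Wu classes}

If $\Omega$ has a free involution $\iota$, let $w\in H^1(\Omega/\iota;\zz/2)$ be the class of the double cover. When $\Omega$ is a space of pairs of distinct points, the powers of $w$ are the van Kampen obstructions.

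\begin{lemma}\label{l:gysin}
Let $\Omega$ be a finite-dimensional ANR with a free involution and with the mod $2$ cohomology of $S^{n-1}$, where $n\geq 2$. Then $w^{n-1}\neq0$ and $w^n=0$. The transfer sends the generator of $H^{n-1}(\Omega;\zz/2)$ to $w^{n-1}$.
\end{lemma}

\begin{proof}
By the Gysin sequence, the kernel of multiplication by $w$ on $H^i(\Omega/\iota;\zz/2)$ is the image of the transfer. So this multiplication is injective for $i\ne n-1$. It follows that $w^{n-1}\ne0$ and, by finite dimensionality, that the cohomology of $\Omega/\iota$ vanishes in degrees at least $n$. Hence the transfer is onto in degree $n-1$.
\end{proof}

The space $\tC(M)=M\times M-\Delta$ has the cohomology of $S^{n-1}$. Its generator $\omega\in H^{n-1}(\tC(M))$ has as coboundary the Thom class of the diagonal. Let $\Omega$ be a compact polyhedron consisting of pairs of distinct points of $C(L)$, invariant under switching the points. By (a), $f_s\times f_s$ maps $\Omega$ to $\tC(M)$ for all large $s$.

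\begin{definition}
The \emph{coarse Wu invariant} of $f$ on $\Omega$ is
$$\CWu_f=(f_s\times f_s)^*\omega\in H^{n-1}(\Omega),\qquad s\gg0.$$
\end{definition}

This is the invariant of \cite[\S4]{schreve}, written for ordered pairs. Lemma \ref{l:gysin} for $\tC(M)$ gives its basic property: \emph{the mod $2$ transfer of $\CWu_f$ is the van Kampen class $w^{n-1}$.}

\section{Linking numbers with flats}\label{s:wu}

Let $\Pi$ be the path with consecutive vertices $a,p,q,b$. For $c\in\{2,3\}$ and $n\ge9$, let $J_c$ be the join of $c$ copies of $\Pi$ and a simplex with $n-3c$ vertices. Thus $J_c$ is contractible, and
$$A_{J_c}=(A_\Pi)^c\times\zz^{n-3c}.$$
The ends of the paths span a full subcomplex
$$S_c=\{a_1,b_1\}*\dots*\{a_c,b_c\}\cong S^{c-1}.$$
The other $n-c$ vertices span a simplex. Its flat $E_c$ has codimension $c$.

\begin{LinkingLemma}
If $J_c$ is a subcomplex of $L$, then for large $s$ the integer $\langle\lambda_{E_c},f_{s*}[S_c]\rangle$ is odd and independent of $s$.
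\end{LinkingLemma}

\begin{proof}
By \eqref{e:far}, the number is defined and constant for large $s$. We will identify it with a value of the coarse Wu invariant. Let
$$T=\{(u,v,h)\in\rr^3:\ v=0\text{ if }h>0,\text{ and }u=0\text{ if }h<0\}.$$
This is a plane with two half-planes attached on opposite sides, along perpendicular lines. Sending $(u,v,h)$ to $up+vq+\max(h,0)a+\max(-h,0)b$ embeds $T$ in $C(\Pi)$ and preserves $\ell^1$-distances. We can therefore regard
$$T'=T^c\times\rr^{n-3c}\subset\rr^n$$
as a subset of $C(J_c)$. In these coordinates, $E_c$ is the subspace where all the $h$-coordinates vanish. Its orthogonal complement $E_c^\perp$ is the cone on $S_c$. Put
$$\Omega=\{(x,y)\in T'\times T':\ |x|_\infty\le1,\ |y|_\infty\le 1,\ |x-y|_\infty=1\}.$$

We claim that the map $\Omega\to\partial[-1,1]^n$ given by $(x,y)\mapsto x-y$ has contractible fibers. A fiber is a product of nonempty intervals and of sets
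$$T\cap(T+\xi)\cap Q,\qquad \xi=(u_0,v_0,h_0),$$
where $Q$ is a coordinate box containing $0$ and $\xi$. If $h_0=0$, this set deformation retracts vertically onto the rectangle $Q\cap\{h=0\}$. If $h_0>0$, it is the union of three convex sets:
\begin{itemize}
\item the segment from $(u_0,0,0)$ to $(u_0,0,h_0)$;
\item the part of $Q$ in the line $\{v=0,\ h=h_0\}$, or in the half-plane $\{v=0,\ h\ge h_0\}$ when $v_0=0$;
\item the part of $Q$ in the line $\{u=u_0,\ h=0\}$, or in the half-plane $\{u=0,\ h\le 0\}$ when $u_0=0$.
\end{itemize}
The last two sets are disjoint, and each meets the segment in one endpoint. The case $h_0<0$ follows by switching $x$ and $y$. This proves the claim.

By the Vietoris--Begle theorem, the difference map induces an isomorphism on cohomology. Lemma \ref{l:gysin} shows that $w^{n-1}\neq0$ on $\Omega/\iota$. So $\CWu_f$ is nonzero mod $2$, and it takes an odd value on a generator of $H_{n-1}(\Omega)$.

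Let $Q_1\subset E_c^\perp$ and $Q_2\subset E_c$ be the $\ell^\infty$-unit balls. The sphere $\partial(Q_1\times Q_2)$ lies in $\Omega$ and maps homeomorphically to $\partial[-1,1]^n$, so it is such a generator. The value of $\CWu_f$ on it is the value of the Thom class of the diagonal on $f_s(Q_1)\times f_s(Q_2)$, that is, the intersection number of these two singular cubes. For large $s$, \eqref{e:far} shows that $f_s(\partial Q_1)$ misses $f(E_c)$, and that $f_s(E_c-\operatorname{int}Q_2)$ misses $f_s(Q_1)$. Up to sign, the intersection number is therefore
$$\langle\theta_{E_c},f_{s*}[Q_1]\rangle=\pm\langle\lambda_{E_c},f_{s*}[\partial Q_1]\rangle.$$
Finally, $\partial Q_1$ is radially homotopic to $S_c$ in $E_c^\perp-0$.
\end{proof}

\section{Equivariant linking numbers}\label{s:eq}

We now connect the circle $S_2$ and the $2$-sphere $S_3$ by a third complex.

\begin{definition}
A finite connected flag complex $X$ is \emph{admissible} if $\dim X\le3$ and $X$ contains $S_2\sqcup S_3$ as a full subcomplex. We then put
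$$L(X)=J_2\cup_{S_2}X\cup_{S_3}J_3 .$$
\end{definition}

This is a union of flag complexes along full subcomplexes, so it is flag. Choose an arc in $X$ from $S_2$ to $S_3$ whose interior misses both, and let $B\simeq S^1\vee S^2$ be its union with $S_2$ and $S_3$. With a basepoint on the arc, $S_2$ and $S_3$ determine elements $t_0\in\pi_1(X)$ and $e_0\in\pi_2(X)$. Let
$$R_m=\zz[t^{\pm1}]/(t-1)^m .$$

\begin{Theorem}\label{t:obstruction}
Suppose that $X$ is admissible and $\updim(A_{L(X)})\le n$. Then there are a homomorphism $\alpha:\pi_1(X)\to\zz$ with $\alpha(t_0)$ odd, and an odd integer $y$, with the following property. For every $m\geq 1$ there is an additive map $\beta_m:\pi_2(X)\to R_m$ such that
$$\beta_m(e_0)=y\qquad\text{and}\qquad\beta_m(\gamma e)=t^{\alpha(\gamma)}\beta_m(e)\quad\text{for all }\gamma\in\pi_1(X),\ e\in\pi_2(X).$$
\end{Theorem}

What matters is that $\beta_m(e_0)$ is an integer independent of $m$, with no terms involving $t-1$.

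\begin{proof}
The complex $X$ is disjoint from the simplices which define $E_2$ and $E_3$. For large $s$ we may therefore put
$$\alpha=f_s^*\lambda_{E_2}\in H^1(X),\qquad y=\langle\lambda_{E_3},f_{s*}[S_3]\rangle .$$
Neither depends on $s$. By the Linking Lemma, $\alpha(t_0)$ and $y$ are odd.

The class $\lambda_{E_2}$ defines an infinite cyclic cover of $M-f(E_2)$. Let $\cR_m$ be the associated local system with fiber $R_m$, on which the generator of the deck group acts by $t$. Let $U_r$ be the set of points at distance more than $r$ from $f(E_2)$. The powers of $t-1$ give a finite filtration of $\cR_m$ whose quotients are the constant system $\zz$. Direct limits are exact, so Lemma \ref{l:alex} gives
\begin{equation}\label{e:lim}
\varinjlim_r H^3(U_r;\cR_m)=0 .
\end{equation}

Let $N$ be the open $1$-neighborhood of $f(C(J_3))$, and let $N_r=N\cap U_r$. We claim that the cyclic cover is trivial over $N_r$ for large $r$. By \eqref{e:far}, there is a radius $\ell$ such that $f$ sends $C'=\{x\in C(J_3):|x|>\ell\}$ into $M-f(E_2)$. Take $g:N\to C(J_3)$ and a homotopy as in Lemma \ref{l:retract}. For large $r$, the tracks starting in $N_r$ avoid $f(E_2)$. They also end far from $f(0)\in f(E_2)$, so $g(N_r)\subset C'$. Thus the restriction of $\lambda_{E_2}$ to $N_r$ is pulled back from $H^1(C')=H^1(OJ_3)$. This group vanishes, because $OJ_3$ is a join with three connected factors $O\Pi$. This proves the claim.

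Fix such an $r$ and a section of the cover over $N_r$. The section identifies $\cR_m|N_r$ with the constant system $R_m$. Restrict $\theta_{E_3}$ to $N_r$ and change coefficients by $\zz\to R_m$. By excision, this defines
$$\Theta\in H^3(N_r,N_r-f(E_3);R_m)\cong H^3(U_r,U_r-f(E_3);\cR_m).$$
By \eqref{e:lim}, the image of $\Theta$ in $H^3(U_{r'};\cR_m)$ is zero for some $r'\ge r$.  Hence the restriction of $\Theta$ to $U_{r'}$ equals $\delta\Lambda$ for some
$$\Lambda\in H^2(U_{r'}-f(E_3);\cR_m).$$

Using \eqref{e:far}, choose $s$ so large that $f_s(X)\subset U_{r'}-f(E_3)$ and $f_s(J_3)\subset N_{r'}$. The local system $f_s^*\cR_m$ on $X$ has monodromy $t^\alpha$. Evaluating $f_s^*\Lambda$ on based spheres therefore gives an equivariant additive map $\beta_m:\pi_2(X)\to R_m$.

Since $J_3$ is contractible, $S_3$ bounds a $3$-chain $D$ in $J_3$. Its image under $f_s$ lies in $N_r$. Using the chosen section, we find that
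$$\langle\Lambda,f_{s*}[S_3]\rangle=\pm\langle\Theta,f_{s*}D\rangle=\pm\langle\theta_{E_3},f_{s*}D\rangle=y .$$
So $\beta_m(e_0)=t^jy$, where $j$ depends on the chosen lift of the basepoint. Replace $\beta_m$ by $t^{-j}\beta_m$.
\end{proof}

\section{Embeddings of octahedralizations}\label{s:emb}

Let $X$ be admissible and $L=L(X)$. Write
$$Z=OJ_2\sqcup OJ_3,\qquad O=OS_2\sqcup OS_3,$$
so that $OL=Z\cup_O OX$. We will embed $Z$ explicitly and treat $OX$ by general position.

\begin{lemma}\label{l:gp}
Suppose that $Z$ is a subpolyhedron of a PL manifold $\Sigma$ of dimension at least $7$, and that it has a neighborhood PL homeomorphic to an open subset of Euclidean space. Suppose that $g:OX\to\Sigma$ is a PL map which is the inclusion on $O$ and sends $OX-O$ into $\Sigma-Z$. Then $OL$ embeds piecewise linearly in $\Sigma$.
\end{lemma}

\begin{proof}
Subdivide so that $O$ is full and so that, in the Euclidean neighborhood, $Z$ is a union of linear simplices and $g$ is linear on each simplex meeting $O$. Move the images of the vertices of these simplices, other than those in $O$, to generic nearby points.

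A small enough move creates no new intersection with $Z$. To see this, take simplices $\tau$ of $O$ and $\zeta$ of $Z$. The set of points $z$ for which some half-open segment $(x,z]$ with $x\in\tau$ meets $\zeta$ is the Minkowski sum $\zeta+\rr_{\ge0}(\zeta-\tau)$, which is a closed polyhedron.

Two simplices of $OX$ have at most eight vertices between them, and none of the generic vertices lies in the affine span of the others. It follows that $g$ is now injective on the simplicial neighborhood of $O$. Since $2\dim OX<\dim\Sigma$, a small general position shift relative to this neighborhood makes $g$ an embedding \cite[Ch.~5]{rs}.
\end{proof}

To embed $Z$, first draw $O\Pi$ on $S^2$. Take the square $p^+q^+p^-q^-$ as the equator, put the two arcs $p^+a^\pm p^-$ in the northern hemisphere, and put the two arcs $q^+b^\pm q^-$ in the southern one. Add a vertex $a^0$ between the northern arcs, joined to $a^+$ and $a^-$. Add $b^0$ in the same way, and extend to a triangulation of $S^2$. Taking joins gives a triangulation
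$$OJ_c\ \subset\ S^2*\dots*S^2*S^{n-3c-1}=S^{n-1}.$$
Define $j:S_c\to S^{n-1}-OJ_c$ by $a_i\mapsto a_i^0$ and $b_i\mapsto b_i^0$. The inclusion of $OS_c$ and the map $j\pi$ are contiguous. They extend to a simplicial map on the usual triangulation of $OS_c\times[0,1]$, and this map sends $OS_c\times(0,1]$ into the complement of $OJ_c$.

For each $c$, the union of $OJ_c$ and the image of this homotopy lies in a PL ball. Place the two balls disjointly in a single copy of $S^{n-1}$. We obtain an embedding $Z\subset S^{n-1}$ and a PL homotopy $h_u:O\to S^{n-1}$ such that
$$h_0=\text{inclusion},\qquad h_1=j\pi,\qquad h_u(O)\cap Z=\emptyset\ \text{ for }u>0.$$
As $Z$ has codimension two, its complement is connected. So $j$ extends over the arc to a PL map $j:B\to S^{n-1}-Z$.

\begin{EmbeddingLemma}
Let $\Sigma$ be a PL $(n-1)$-manifold containing a copy of a neighborhood in $S^{n-1}$ of the union of $Z$ and the images of $h$ and $j$. If $j$ extends to a map $X\to\Sigma-Z$, then $OL$ embeds piecewise linearly in $\Sigma$.
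\end{EmbeddingLemma}

\begin{proof}
We may assume that the extension, also denoted $j$, is PL. Let $N$ be a regular neighborhood of $O$ in $OX$. Choose a PL map $\kappa:OX\to OX$ which is the identity on $O$ and sends $N$ into $O$. Choose a PL function $u:N\to[0,1]$ which vanishes exactly on $O$ and equals $1$ on the frontier of $N$. Set
$$g(x)=\begin{cases}h_{u(x)}(\kappa(x))&\text{if }x\in N,\\ j\pi\kappa(x)&\text{otherwise.}\end{cases}$$
The formulas agree on the frontier, and Lemma \ref{l:gp} applies to $g$.
\end{proof}

\begin{Theorem}\label{t:bounds}
For every admissible $X$,
$$n\le\obdim(A_L)\le\updim(A_L)\le\actdim(A_L)\le n+1.$$
If $X$ retracts onto $B$, then $A_L$ is a subgroup of the fundamental group of a closed aspherical $n$-manifold, and all three dimensions equal $n$.
\end{Theorem}

\begin{proof}
The group $A_\Pi$ contains $F_2\times\zz$, so $A_L$ contains $(F_2)^3\times\zz^{n-6}$. This gives $\obdim(A_L)\ge n$ by \cite{bkk}. For the upper bound, put $Z$ in the hyperplane $\rr^{n-1}\subset\rr^n$, and extend the inclusion of $O$ by sending $OX-O$ to the open upper half-space. Then apply Lemmas \ref{l:gp} and \ref{l:act}.

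If $X$ retracts onto $B$, then $j$ extends to $X\to S^{n-1}-Z$. The Embedding Lemma and Lemma \ref{l:act} finish the proof.
\end{proof}

\section{The examples}\label{s:ex}

Each example starts with a CW complex $Y$, obtained from $B$ by attaching finitely many cells of dimension at most $3$. To convert $Y$ to an admissible complex, represent each attaching map simplicially and attach its simplicial mapping cone. Then use (F2), which is a partial barycentric subdivision, to make the result flag with $S_2\sqcup S_3$ full. We get an admissible $X$ which is homotopy equivalent to $Y$ relative to $B$. The attaching maps below are words in given loops, or integer combinations of translates of given spheres, so the conversion is algorithmic.

We will use one arithmetic fact. Let $\zeta$ be a root of unity of order $p^e>1$, with $p$ prime. Then $\zeta-1$ has norm $\pm p$, and hence
\begin{equation}\label{e:krull}
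\bigcap_m(\zeta-1)^m\,\zz[\zeta]=0.
\end{equation}

\subsection{Diophantine equations}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $P$ have degree at most $d$, and let
$$H(z_0,\dots,z_k)=z_0^d\,P(z_1/z_0,\dots,z_k/z_0).$$
Form the wedge of $B$ with circles $t_1,\dots,t_k$ and $2$-spheres $e_1,\dots,e_{k+1}$. Let $Y$ be the result of attaching $3$-cells along the following elements of $\pi_2$:
\begin{align}
&(t_i-1)e_0-(t_0-1)e_i,\qquad 1\le i\le k,\label{e:r1}\\
&H(t_0-1,\dots,t_k-1)\,e_0-(t_0-1)^{d+1}e_{k+1}.\label{e:r2}
\end{align}
In \eqref{e:r2}, the factors of each monomial are written in any fixed order. Let $X$ be the corresponding admissible complex and $L=L(X)$. By Theorem \ref{t:bounds}, it suffices to prove the following two statements.

\medskip\noindent
\emph{If $P$ has an integer zero $(n_1,\dots,n_k)$, then $Y$ retracts onto $B$.}
The module $\pi_2(B)$ is freely generated by $e_0$ over $\zz[t_0^{\pm1}]$. The Laurent polynomial $u_i=(t_0^{n_i}-1)/(t_0-1)$ takes the value $n_i$ at $t_0=1$. Therefore $P(u_1,\dots,u_k)=(t_0-1)u_{k+1}$ for some Laurent polynomial $u_{k+1}$. Retract the wedge onto $B$ by $t_i\mapsto t_0^{n_i}$ and $e_i\mapsto u_ie_0$. This kills \eqref{e:r1}. It also kills \eqref{e:r2}, because
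$$H(t_0-1,t_0^{n_1}-1,\dots,t_0^{n_k}-1)=(t_0-1)^dP(u_1,\dots,u_k).$$
So the retraction extends over the $3$-cells.

\medskip\noindent
\emph{If $\updim(A_L)\le n$, then $P$ has an integer zero.}
Take $\alpha$, $y$ and $\beta_m$ from Theorem \ref{t:obstruction}, and put $x_i=\alpha(t_i)$. Both $x_0$ and $y$ are nonzero. Applying $\beta_m$ to \eqref{e:r1} shows that
$$y\,(t^{x_i}-1)\in\big(t^{x_0}-1,\ (t-1)^m\big)\subset\zz[t^{\pm1}]\qquad\text{for every }m.$$
Let $p^e>1$ be a prime power dividing $x_0$, and substitute for $t$ a root of unity $\zeta$ of order $p^e$. By \eqref{e:krull}, $y(\zeta^{x_i}-1)=0$, so $p^e$ divides $x_i$. Thus every $x_i/x_0$ is an integer.

Now apply $\beta_{d+1}$ to \eqref{e:r2}. Since $t^x-1\equiv x(t-1)$ modulo $(t-1)^2$, we get
$$y\,H(x_0,\dots,x_k)\,(t-1)^d=0\quad\text{in }R_{d+1}.$$
The element $(t-1)^d$ has infinite additive order in $R_{d+1}$. Hence $H(x_0,\dots,x_k)=0$, and $(x_1/x_0,\dots,x_k/x_0)$ is an integer zero of $P$.
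\end{proof}

\begin{remark}
All the actions above extend to the right-angled Coxeter group $W_{OL}$, which contains $A_L$. So $\actdim(W_{OL})=\actdim(A_L)$ in these examples, and the action dimension of right-angled Coxeter groups is not computable either. The bound $n\ge9$ comes from $J_3$. We do not know what happens for $4\le n\le8$.
\end{remark}

\subsection{A group for which the van Kampen bound is not sharp}

\begin{proof}[Proof of Theorem \ref{t:ob}]
Form the wedge of $B$ with a circle $t_1$ and a $2$-sphere $e_1$. Attach a $2$-cell and a $3$-cell which impose the relations
$$t_0=t_1^3,\qquad e_0=(1+t_1+t_1^2)\,e_1 .$$
Call the result $Y$, and form $X$ and $L$ as before. Note that $H_*(Y,B;\zz/2)=0$.

Suppose that $\updim(A_L)\le n$, and apply Theorem \ref{t:obstruction}. The integer $x=\alpha(t_1)$ is nonzero, and $y$ lies in the ideal $(1+t^x+t^{2x},(t-1)^m)$ for every $m$. There is a root of unity $\zeta$, of order a power of $3$, such that $\zeta^x$ has order $3$. Substituting $\zeta$ and using \eqref{e:krull} gives $y=0$, a contradiction. So $\updim(A_L)=n+1$ by Theorem \ref{t:bounds}.

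To bound the obstructor dimension, we embed $OL$ in a mod $2$ homology sphere. Attach handles to $S^{n-1}\times[0,1]$ along its top, one for each cell of $Y-B$, following the attaching maps composed with $j$. The attaching spheres have dimension at most $2$. They can be chosen embedded in the complement of $Z$ and disjoint from the images of $h$ and $j$. Frame the $1$- and $2$-handles so that the cobordism remains spin. The last attaching sphere then has trivial normal bundle.

Let $W$ be the resulting cobordism and $\Sigma$ its top. Then $W-(Z\times[0,1])$ is homotopy equivalent to $(S^{n-1}-Z)\cup_jY$. At every stage, the dual handles have index at least $n-3\ge6$, so maps of complexes of dimension at most $3$ can be pushed to the top. This justifies the choice of attaching spheres, and it shows that $j$ extends to a map $Y\to\Sigma-Z$. By the Embedding Lemma, $OL$ embeds in $\Sigma$. Moreover, $H_*(W,S^{n-1};\zz/2)\cong H_*(Y,B;\zz/2)=0$, so $\Sigma$ is a mod $2$ homology sphere by duality.

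By (F1)--(F3), $A_L$ acts properly on the Davis complex $\mathcal D$ of a flag triangulation of $\Sigma$. This is a contractible polyhedral mod $2$ homology $n$-manifold. By Alexander duality in $\mathcal D\times\mathcal D$, the space $\tC(\mathcal D)$ has the mod $2$ cohomology of $S^{n-1}$. Lemma \ref{l:gysin} gives $w^n=0$ on its quotient.

The argument of \cite{bkk} now applies with $\mathcal D$ in place of a manifold. If $\obdim(A_L)>n$, then for some $m\ge n-1$ there is an $m$-obstructor $K$ whose infinite cone has a proper expanding map to $EA_L$, and hence to $\mathcal D$. After rescaling, this sends disjoint simplices of the finite cone on $K$ to disjoint sets. The finite cone is an $(m+1)$-obstructor by the Cone Lemma of \cite{bkk}, so $w^{m+1}\ne0$ on the quotient of $\tC(\mathcal D)$. This is a contradiction, and therefore $\obdim(A_L)=n$.
\end{proof}

\begin{thebibliography}{99}\small

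\bibitem{ap} K. Adiprasito and Z. Pat\'akov\'a, \emph{A higher-dimensional version of F\'ary's theorem}, Bull. Lond. Math. Soc. 57 (2025).

\bibitem{ados} G. Avramidi, M. W. Davis, B. Okun and K. Schreve, \emph{The action dimension of right-angled Artin groups}, Bull. Lond. Math. Soc. 48 (2016), 115--126.

\bibitem{bf} M. Bestvina and M. Feighn, \emph{Proper actions of lattices on contractible manifolds}, Invent. Math. 150 (2002), 237--256.

\bibitem{bkk} M. Bestvina, M. Kapovich and B. Kleiner, \emph{Van Kampen's embedding obstruction for discrete groups}, Invent. Math. 150 (2002), 219--235.

\bibitem{ckmvw} M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek, L. Vok\v r\'inek and U. Wagner, \emph{Extendability of continuous maps is undecidable}, Discrete Comput. Geom. 51 (2014), 24--66.

\bibitem{dh} M. W. Davis and J. Huang, \emph{Determining the action dimension of an Artin group by using its complex of abelian subgroups}, Bull. Lond. Math. Soc. 49 (2017), 725--741.

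\bibitem{dls} M. W. Davis, G. Le and K. Schreve, \emph{Action dimensions of some simple complexes of groups}, J. Topol. 12 (2019), 1266--1314.

\bibitem{dong} R. Dong, \emph{Linear equations with monomial constraints and decision problems in abelian-by-cyclic groups}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2025.

\bibitem{droms} C. Droms, \emph{Graph groups, coherence, and three-manifolds}, J. Algebra 106 (1987), 484--489.

\bibitem{fwz} M. Filakovsk\'y, U. Wagner and S. Zhechev, \emph{Embeddability of simplicial complexes is undecidable}, Proc. ACM--SIAM Symposium on Discrete Algorithms, 2020.

\bibitem{fk} M. Freedman and V. Krushkal, \emph{Geometric complexity of embeddings in $\rr^d$}, Geom. Funct. Anal. 24 (2014), 1406--1430.

\bibitem{fkt} M. Freedman, V. Krushkal and P. Teichner, \emph{Van Kampen's embedding obstruction is incomplete for $2$-complexes in $\rr^4$}, Math. Res. Lett. 1 (1994), 167--176.

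\bibitem{iversen} B. Iversen, \emph{Cohomology of sheaves}, Springer, 1986.

\bibitem{kk} M. Kapovich and B. Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005), 279--352.

\bibitem{ks} R. Karasev and A. Skopenkov, \emph{Some `converses' to intrinsic linking theorems}, arXiv:2008.02523.

\bibitem{ky} S. Kojima and M. Yamasaki, \emph{Some new invariants of links}, Invent. Math. 54 (1979), 213--228.

\bibitem{mat} Yu. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem{mtw} J. Matou\v sek, M. Tancer and U. Wagner, \emph{Hardness of embedding simplicial complexes in $\rr^d$}, J. Eur. Math. Soc. 13 (2011), 259--295.

\bibitem{rs} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1982.

\bibitem{schreve} K. Schreve, \emph{Properly discontinuous actions versus uniform embeddings}, arXiv:1903.03648.

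\bibitem{ss} J. Segal and S. Spie\.z, \emph{Quasi embeddings and embeddings of polyhedra in $\rr^m$}, Topology Appl. 45 (1992), 275--282.

\bibitem{sk} A. Skopenkov, \emph{Extendability of simplicial maps is undecidable}, arXiv:2008.00492.

\end{thebibliography}
\end{document}
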